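\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Magic angles and theta functions]{Magic angles of twisted bilayer graphene\\ as zeros of theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all magic angles of the chiral model of twisted bilayer graphene for an $L^p$-dense family of real analytic tunnelling potentials with the physical symmetries. They are the points where a line in a hyperelliptic Jacobian meets two theta divisors, and the multiplicities of these divisors give the multiplicity of the flat band. This yields a Weyl law, and explicit potentials whose magic angles form shifted lattices. The structure survives perturbation: for an open set of analytic potentials subject to three linear conditions, which includes trigonometric polynomials, we prove a Bohr--Sommerfeld rule and a Weyl law in every direction of the complex plane.
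\end{abstract}

\maketitle

\section{Introduction and statement of results}

Two sheets of graphene rotated against each other by a small angle are described by the Hamiltonian of Bistritzer and MacDonald \cite{BM}. Its chiral limit \cite{TKV} is
\[
H(\alpha)=\begin{pmatrix}0&D(\alpha)^*\\ D(\alpha)&0\end{pmatrix},\quad
D(\alpha)=2D_{\bar z}+\alpha V,\quad
V=\begin{pmatrix}0&U(z)\\ U(-z)&0\end{pmatrix},
\]
where $D_{\bar z}=-i\partial_{\bar z}$ and $1/\alpha$ is proportional to the angle. Put $\omega=e^{2\pi i/3}$, $\Lambda=\ZZ\oplus\omega\ZZ$, $K=4\pi/3$ and $\chi(\gamma)=e^{iK\re\gamma}$. We call a smooth potential \emph{admissible} if it has the symmetries of the Bistritzer--MacDonald potential:
\begin{equation}\label{eq:sym}
U(z+\gamma)=\chi(\gamma)U(z),\ \ \gamma\in\Lambda,\qquad U(\omega z)=\omega U(z),\qquad \overline{U(\bar z)}=-U(-z).
\end{equation}
Let $L^2_0$ be the space of $u\in L^2_{\rm loc}(\CC;\CC^2)$ with $u(z+\gamma)=\operatorname{diag}(\bar\chi(\gamma),\chi(\gamma))u(z)$. For $p\in\ZZ_3$, let $L^2_{0,p}$ be the subspace on which $u(\omega z)=\bar\omega^pu(z)$.

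A number $\alpha\in\CC$ is \emph{magic}, $\alpha\in\mathcal A$, if $H(\alpha)$ has a flat band at zero energy. By \cite{BEWZ} and \cite[Theorem 1]{BHZ}, this happens exactly when
\[
m(\alpha):=\dim\ker_{L^2_0}D(\alpha)>0,
\]
and the flat band then has multiplicity $2m(\alpha)$. Equivalently, $1/\alpha$ is an eigenvalue of the compact operator $T=-(2D_{\bar z})^{-1}V$, which preserves each $L^2_{0,p}$. Simple magic angles come from $L^2_{0,2}$, and double ones from $L^2_{0,0}$ and $L^2_{0,1}$ together \cite[Theorem 2]{BHZ}. We write $N_1(\Omega)$ and $N_2(\Omega)$ for the number of $\alpha\in\Omega$ coming from $L^2_{0,2}$ and from $L^2_{0,0}$ respectively, counted with algebraic multiplicity.

Becker, Embree, Wittsten and Zworski \cite{BEWZ} showed that there are $O(R^2)$ magic angles with $|\alpha|\le R$. For the Bistritzer--MacDonald potential, Watson and Luskin \cite{WL} proved that a real one exists. Becker, Humbert and Zworski proved that there are infinitely many complex ones \cite{BHZ1}, and infinitely many degenerate ones \cite{BHZ}. Their arguments use traces and the transcendence of $\pi$, and do not locate large magic angles. Computations show a regular pattern in the plane and evenly spaced points on the real axis. Explaining this is a main theme of the survey \cite{Zw}; see Open Problem 1 there. Dyatlov, Zeng and Zworski \cite{DZZ} gave a heuristic quantization rule for a scalar model, and a rigorous one for a separable model.

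We show that the pattern is that of a theta divisor, exactly for a dense family of potentials and asymptotically for a class containing trigonometric polynomials. Let $\phi$ be the meromorphic function with
\begin{equation}\label{eq:phi}
\phi(z+\gamma)=\chi(\gamma)\phi(z),\quad \phi(\omega z)=\phi(z),\quad \phi(-z)=1/\phi(z),\quad \overline{\phi(-\bar z)}=\phi(z),
\end{equation}
and $\phi(0)=1$, which has one zero $z_0$ and one pole $-z_0$ modulo $\Lambda$ (see \S\ref{s:curve}). The points $\pm z_0$ are the stacking points $\pm i/\sqrt3$. We put $t=\phi^3$.

\medskip\noindent
{\bf Definition} (Potentials of finite genus). {\em An admissible $U\not\equiv0$ has genus $g$ if
\begin{equation}\label{eq:ratio}
U(z)=r(z)\,U(-z),\qquad r=\frac{P(t)}{\phi\,Q(t)},
\end{equation}
where $P,Q$ are polynomials of degree $g$, and $tPQ$ has simple roots, none equal to $1$.}

\medskip
Only the quotient $U(z)/U(-z)$ is constrained, so for given $P,Q$ these potentials depend on a free function. We attach to them the curve
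\[
\Sigma:\quad y^2=tP(t)Q(t),
\]
of genus $g$. Let $p_k(t)\,dt/y$, $1\le k\le g$, be its normalized holomorphic differentials and $\tau$ its period matrix. Define $v\in\CC^g$ by
\begin{equation}\label{eq:v}
v_k=\frac i\pi\int_{\CC/\Lambda}U\,\phi\,\phi'\,\frac{p_k(t)}{P(t)}\,dm(z).
\end{equation}
Let $[a]$ be the point of $\Sigma$ over a branch point $a$, and put
\[
[Q]=\sum_{Q(a)=0}[a],\qquad \Delta_1=[Q]-[\infty],\qquad \Delta_2=[Q]-[0].
\]
Both $2\Delta_1$ and $2\Delta_2$ are canonical divisors. So there are Riemann theta functions $\Theta_1,\Theta_2$ with half-integer characteristics such that $\Theta_j(x)=0$ exactly when the divisor class $\Delta_j+x$ is effective.

\begin{theo}[Exact solution]\label{t:exact}
If $U$ has genus $g$, then
\[
\mathcal A=\{\alpha:\Theta_1(\alpha v)\,\Theta_2(\alpha v)=0\},\qquad
m(\alpha)=\mult_{\alpha v}\Theta_1+2\mult_{\alpha v}\Theta_2,
\]
where $\mult_x$ is the multiplicity at $x$ of a function on $\CC^g$. The algebraic multiplicity of $1/\alpha$ is the order of vanishing of $\alpha\mapsto\Theta_1(\alpha v)$ on $L^2_{0,2}$, and that of $\alpha\mapsto\Theta_2(\alpha v)$ on each of $L^2_{0,0}$ and $L^2_{0,1}$.
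\end{theo}

As an example, take $P=t-2$, $Q=1-2t$ and
\begin{equation}\label{eq:star}
U_\star=\frac{(\phi^3-2)\,\overline{\phi\phi'}}{(1+|\phi|^2)^4},\qquad
a=6\int_0^{1/2}\frac{dt}{|y|},\qquad b=6\int_{1/2}^2\frac{dt}{|y|}.
\end{equation}
The magic angles of $U_\star$ are exactly the points
\begin{equation}\label{eq:lattice}
(2k+1)a+i\ell b,\qquad k,\ell\in\ZZ.
\end{equation}
They are double for even $\ell$ and simple for odd $\ell$. In particular the real ones are equally spaced and all double, a pattern seen numerically for the potential $U_2$ in \cite{BHZ}.

Every admissible potential is a limit of solvable ones.

\begin{theo}[Density]\label{t:dense}
For every admissible $U$ and $2<p<\infty$ there are real analytic potentials of finite genus, with $v\neq0$, converging to $U$ in $L^p_{\rm loc}$. The corresponding operators $T$ converge in norm. Hence the magic angles of $U$, with their algebraic multiplicities, are locally the limits of the zeros in Theorem \ref{t:exact}.
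\end{theo}

\begin{theo}[Weyl law and real magic angles]\label{t:weyl}
Let $U$ have finite genus and put $\mathbf c=\bar v\cdot(\im\tau)^{-1}v$. For every bounded convex open set $\Omega$,
\[
N_j(R\Omega)=\mathbf c\,|\Omega|\,R^2+O(R),\qquad j=1,2.
\]
The limit of $|\mathcal A\cap[0,R]|/R$ as $R\to\infty$ exists. If some real magic angle has odd algebraic multiplicity on one of the spaces $L^2_{0,p}$, then the real magic angles have bounded gaps.
\end{theo}

Trigonometric polynomials never have finite genus (see \S\ref{s:trig}). We reach some of them by a perturbation argument which is uniform as $\alpha\to\infty$. Let $\mathscr V_\varrho$ be the real Banach space of admissible potentials of the form $U(z,\bar z)$, with $U(z,w)$ bounded and holomorphic in the tube $X_\varrho=\{|w-\bar z|<\varrho\}$, which satisfy
\begin{equation}\label{eq:three}
\partial_zU(0)=0,\qquad U(-z_0)=0,\qquad \partial_{\bar z}^3U(-z_0)=0 .
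\end{equation}

\begin{theo}[Bohr--Sommerfeld rule]\label{t:trig}
There are $\varrho>0$ and an open set $\mathscr U\subset\mathscr V_\varrho$, containing trigonometric polynomials, with the following properties for $U\in\mathscr U$.

All but finitely many magic angles are simple or double. There are curves $\Sigma_\theta$ of genus one and numbers $v_\theta\ne0$, continuous in $\theta\in\RR$, such that for $j=1,2$ and $\varphi\in C_{\rm c}(\CC)$,
\begin{equation}\label{eq:BS}
\sum_{m(\alpha)=j}\varphi(\alpha-Re^{i\theta})-\sum_{\Theta_j^\theta(\alpha v_\theta)=0}\varphi(\alpha-Re^{i\theta})\longrightarrow0,\qquad R\to\infty,
\end{equation}
uniformly in $\theta\in[0,2\pi]$. Here $\Theta^\theta_j$ are the theta functions of $\Sigma_\theta$. Consequently, for every interval $I\subset[0,2\pi]$ and $j=1,2$,
\begin{equation}\label{eq:sector}
|\{\alpha: m(\alpha)=j,\ |\alpha|\le R,\ \arg\alpha\in I\}|=\frac{R^2}2\int_I\frac{|v_\theta|^2}{\im\tau_\theta}\,d\theta+o(R^2).
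\end{equation}
\end{theo}

So the large simple and double magic angles lie asymptotically on two translates of a lattice which depends on $\arg\alpha$.

Finally, \cite{BHZ} and \cite{IN} show that $m(\alpha)$ is never a positive multiple of three, and \cite{BHZ} shows that generically $m(\alpha)\le2$. Allowing multiple zeros of $r$ gives explicit potentials with every other multiplicity.

\begin{theo}[Higher multiplicities]\label{t:mult}
Let $n\equiv1 \bmod 3$ be an integer. The real analytic admissible potential
\[
U=2\pi\,\partial_{\bar z}\frac{\phi^n}{1+|\phi|^{2n}}
\]
has $\mathcal A=\ZZ+\frac12$, and $m(\alpha)=|n|$ for every $\alpha\in\mathcal A$. There is also a non-zero real analytic admissible potential with $\mathcal A=\emptyset$.
\end{theo}

\noindent{\bf Remark.} The Bistritzer--MacDonald potential is covered by Theorem \ref{t:dense}. It does not satisfy \eqref{eq:three}, and we do not obtain a Weyl law for it.

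\medskip
That $D(\alpha)$ defines a holomorphic vector bundle is used in \cite{PM}, \cite{IN} and \cite{DZZ}. The passage to a line bundle moving linearly on a spectral curve is the classical method of \cite{Kr}, \cite{Hi} and \cite{BNR}; our point is that it applies to this model. The proof of Theorem \ref{t:trig} deforms the torus into the complex domain until the action is real. This is in the spirit of Melin and Sj\"ostrand \cite{MS}, of the Stokes loops of \cite{DZZ}, and of Boutroux's condition for Painlev\'e equations. The remaining error is removed by its oscillation, as in Bukhgeim's work \cite{Bu}.

\section{The spectral curve}\label{s:curve}

Let $\wp$ be the Weierstrass function of $\Lambda$ and let $z_0$ be one of $\pm i/\sqrt3$. Recall that $\wp(\omega z)=\omega\wp(z)$ and that $\wp$ has simple zeros at $\pm z_0$. The function
\[
t=\frac{\wp'(z)-\wp'(z_0)}{\wp'(z)+\wp'(z_0)}
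\]
is the quotient map of $\CC/\Lambda$ by $z\mapsto\omega z$. It has degree three and is totally ramified at the fixed points $z_0,0,-z_0$, where $t=0,1,\infty$. So it has a meromorphic cube root $\phi$ with $\phi(0)=1$.

Translations multiply $\phi$ by a rotation invariant character. This character is non-trivial, since no elliptic function has degree one. It is therefore $\chi$ or $\bar\chi$, and we choose the sign of $z_0$ so that it is $\chi$. The other identities in \eqref{eq:phi} follow by comparing divisors and values at $0$.

Fix $P,Q$ as in the definition, with complex coefficients allowed. We call $V=\left(\begin{smallmatrix}0&V_+\\ V_-&0\end{smallmatrix}\right)$ \emph{subordinate} to $r$ if $V_\pm\in L^\infty$ and
\[
V_+=rV_-,\qquad V_\pm(z+\gamma)=\chi(\gamma)^{\pm1}V_\pm(z),\qquad V_\pm(\omega z)=\omega V_\pm(z).
\]
With $\sqrt r:=y/(\phi^2Q)$ we then have
\begin{equation}\label{eq:J}
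V\,d\bar z=\lambda J,\qquad J=\begin{pmatrix}0&\sqrt r\\ 1/\sqrt r&0\end{pmatrix},\qquad \lambda=\sqrt r\,V_-\,d\bar z .
\end{equation}
The form $\lambda$ is invariant under translations and rotations. It descends to an integrable $(0,1)$-form on $\Sigma$, and we put
\[
v(V)=\Big(\frac1{4\pi}\int_\Sigma\lambda\wedge\frac{p_k\,dt}y\Big)_{k=1}^g .
\]
The curve $\Sigma$ covers the $t$-line twice and $\CC/\Lambda$ covers it three times. Since $d\bar z\wedge dz=2i\,dm$, this definition agrees with \eqref{eq:v}.

\begin{prop}\label{p:abel}
Let $V^0,V^1$ be subordinate to $r$ and put $x(\alpha)=v(V^0)+\alpha v(V^1)$. Let $j=1$ if $p=2$, and $j=2$ if $p=0,1$. Then
\[
\dim\ker_{L^2_{0,p}}(2D_{\bar z}+V^0+\alpha V^1)=\mult_{x(\alpha)}\Theta_j .
\]
If $\Theta_j(x(\alpha))\not\equiv0$, its order of vanishing is the algebraic multiplicity of $\alpha$ as a characteristic value of this family of operators.
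\end{prop}

\begin{proof}
\underline{Step 1 (Holomorphic functions).} Choose $k\in\{0,1,2\}$ with $k\equiv-p \bmod 3$. The elliptic function $q=\wp\,(t-1)$ satisfies $q(\omega z)=\omega q(z)$. It has simple zeros at $0$ and $z_0$, and a double pole at $-z_0$. A meromorphic $u$ with the symmetries of $L^2_{0,p}$ can be written uniquely as
\[
u=q^k\big(\phi^{-1}h_1(t),\ \phi\,h_2(t)\big).
\]
It is holomorphic exactly when $h_1,h_2$ are holomorphic for $t\ne0,\infty$ and their orders at $0$ and $\infty$ are at least as follows:
\[
\begin{array}{c|ccc}
&k=0&k=1&k=2\\ \hline
t=0&(1,0)&(0,0)&(0,-1)\\
t=\infty&(0,1)&(1,1)&(1,2)
\end{array}
\]
Define
\[
\mathcal Fu=q^{-k}\phi\,(u_1+\sqrt r\,u_2)=h_1+(y/Q)h_2 .
\]
Every meromorphic function on $\Sigma$ has this form for a unique pair $h_1,h_2$. The function $y/Q$ has simple zeros at $[0]$ and over the roots of $P$, and simple poles at $[\infty]$ and over the roots of $Q$. At a branch point the two summands have orders of opposite parity, so they cannot cancel. Hence, locally over the $t$-line, $\mathcal F$ identifies holomorphic $u$ with sections of $\mathcal O(\Delta)$, where
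\[
\Delta=[Q]+(k-1)[0]-k[\infty].
\]
This is $\Delta_2$ for $k=0$ and $\Delta_1$ for $k=1$. For $k=2$ it is linearly equivalent to $\Delta_2$, because $2[0]\sim2[\infty]$.

\underline{Step 2 (Adding the potential).} Let $V=V^0+\alpha V^1$. Cover the $t$-line by small discs $O_i$ whose overlaps avoid $1$ and the branch points. On the preimage of $O_i$ in $\CC$ there is a continuous off-diagonal matrix $X_i\in W^{1,3}_{\rm loc}$ with
\[
\partial_{\bar z}X_i=V,\qquad (X_i)_{12}=r(X_i)_{21},
\]
which commutes with translations and rotations. To see this, work on one component, on which $r$ or $1/r$ is holomorphic. In the first case solve $\partial_{\bar z}(X_i)_{21}=V_-$ and multiply by $r$; the second case is symmetric. Then average over the finite stabilizer of the component and transport to the other components. We can take $X_i$ affine in $\alpha$.

We have $X_i=s_iJ$, where $s_i$ is a continuous function on the part of $\Sigma$ over $O_i$ and $\bar\partial s_i=\lambda$. Since $X_i$ commutes with $V$, the solutions of $(2D_{\bar z}+V)u=0$ over $O_i$ are $u=e^{-iX_i/2}u^i$ with $u^i$ holomorphic. The identity $(1,\sqrt r)J=(1,\sqrt r)$ gives
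\[
\mathcal Fu=e^{-is_i/2}\mathcal Fu^i .
\]
Therefore the kernel on $L^2_{0,p}$ is isomorphic to $H^0(\Sigma,\mathcal O(\Delta)\otimes M)$, where $M$ has transition functions $e^{i(s_i-s_{i'})/2}$.

Up to sign, $M$ is the exponential of the Dolbeault class of $\frac i2\lambda$. The exponential of a class $\mu$ corresponds to the point $(\frac1{2\pi i}\int\mu\wedge p_kdt/y)_k$ of the Jacobian. So $M$ corresponds to $\pm x(\alpha)$, and the sign is immaterial because the divisor of $\Theta_j$ is symmetric. Riemann's singularity theorem \cite[Chapter VI]{ACGH} states that $h^0(\Delta_j+x)=\mult_x\Theta_j$. This proves the first claim.

\underline{Step 3 (Algebraic multiplicities).} Steps 1 and 2 remain valid for $\alpha=\alpha_0+\epsilon$ with coefficients in $\CC[\epsilon]/(\epsilon^N)$. For large $N$, the complex dimension of the kernel over this ring is the algebraic multiplicity of $\alpha_0$.

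Locally on the Jacobian, and compatibly with base change, $H^0(\Delta_j+x)$ is the kernel of a square holomorphic matrix whose determinant defines the theta divisor \cite[Chapter IV]{ACGH}. By the Smith normal form of this matrix along $x(\alpha)$, the dimension over $\CC[\epsilon]/(\epsilon^N)$ equals, for large $N$, the order of vanishing of $\Theta_j(x(\alpha))$ at $\alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exact}]
Apply Proposition \ref{p:abel} with $V^0=0$. Since $2D_{\bar z}$ is invertible on $L^2_0$, we have $\Theta_j(0)\neq0$, so both of its statements apply.
\end{proof}

We next give examples. Let $P$ be real of odd degree $g$, let $Q=t^gP(1/t)$, and assume that $P,Q$ are as in the definition. Put
\begin{equation}\label{eq:UP}
U_P=\frac{P(t)\,\overline{\phi\,\phi'\,t^{(g-1)/2}}}{(1+|\phi|^2)^{3g+1}} .
\end{equation}
By \eqref{eq:phi}, $U_P$ satisfies \eqref{eq:sym}, and $U_P(-z)$ is given by the same formula with $\phi Q$ in place of $P$. So $U_P$ is real analytic, also at $-z_0$, and has genus $g$. Replacing $p_k$ in \eqref{eq:v} by $t^{(g-1)/2}$ makes the integrand non-negative, so $v\ne0$.

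For $U_\star$ and the differential $dt/y$, formula \eqref{eq:v} gives
\[
\frac i\pi\int_\CC\frac{|x|^2}{(1+|x|^2)^4}\,dm(x)=\frac i6 .
\]
The zeros of $\Theta_2$ and $\Theta_1$ are the half-periods $[\frac12]-[0]$ and $[\frac12]-[\infty]\sim[2]-[0]$. Since $y$ is imaginary on $(0,\frac12)$ and real on $(\frac12,2)$, we obtain \eqref{eq:lattice}.

\section{Density and counting}

\begin{proof}[Proof of Theorem \ref{t:dense}]
The real analytic function $\psi_0=\partial_{\bar z}(1+|\phi|^2)^{-1}$ is even and $\Lambda$-periodic, and it satisfies the last two identities in \eqref{eq:sym}. Hence, almost everywhere,
\[
U=\psi_0F,\qquad F=\phi\,h(t),
\]
with $h$ measurable and $h(\bar t)=\overline{h(t)}$.

Approximate $h$ in measure by step functions on disjoint closed squares, and apply Runge's theorem. This shows that $h$ is an almost everywhere limit of real polynomials. Perturbing these, we see that $h$ is also an almost everywhere limit of functions $h_n=A/(tB)$, where $A,B$ are generic real polynomials of degrees $d$ and $d-1$.

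Put $F_n=\phi\,h_n(t)$ and let $A^*,B^*$ be the reversed polynomials. Then
\[
\frac{F_n(z)}{F_n(-z)}=\frac{P}{\phi Q},\qquad P=AB^*,\quad Q=A^*B,
\]
and $P,Q$ are as in the definition, with $g=2d-1$. The potentials
\[
U_{n,M}(z)=\frac{\psi_0(z)F_n(z)}{1+M^{-2}(|F_n(z)|^2+|F_n(-z)|^2)}
\]
are admissible and have genus $g$. They are real analytic, also at the poles of $F_n(\pm z)$, and $|U_{n,M}|\le M|\psi_0|$. Letting $n\to\infty$ and then $M\to\infty$, dominated convergence gives $U_{n,M}\to U$ in $L^p$. Adding a small real multiple of \eqref{eq:UP} makes $v\ne0$.

Finally, multiplication by an $L^p$ function maps $L^2$ to $L^{2p/(p+2)}$, and $(2D_{\bar z})^{-1}$ maps that space to $L^2$. So the operators $T$ converge in norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weyl}]
The function
\[
h(x)=\log|\Theta_j(x)|-\pi\im x\cdot(\im\tau)^{-1}\im x
\]
is defined on the Jacobian. The counting measure of the zeros of $\Theta_j(\alpha v)$ equals
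\begin{equation}\label{eq:PL}
\mathbf c\,dm+\tfrac1{2\pi}\Delta_\alpha\,h(\alpha v).
\end{equation}
Let $Z$ be the closure of $\CC v$ in the Jacobian; it is a compact group. For $x\in Z$ the set $x+\CC v$ is dense in $Z$. Since $\Theta_j(0)\ne0$, the function $\mu\mapsto\Theta_j(x+\mu v)$ does not vanish identically. By compactness of $Z$, the integral of $|h(\alpha v)|$ over a unit disc and the number of zeros in that disc are bounded, independently of the disc.

Now test \eqref{eq:PL} against the indicator function of $R\Omega$, mollified at scale one. All errors come from $O(R)$ unit discs along the boundary. This proves the Weyl law.

Let $Z'$ be the closure of $\RR v$, and for $x\in Z'$ let $n(x)$ be the number of $s\in[0,1)$ with $(\Theta_1\Theta_2)(x+sv)=0$. The function $n$ is bounded. Its level sets are subanalytic \cite{BiMi}, so it is Riemann integrable. We have
\[
|\mathcal A\cap[0,R]|=\int_0^Rn(sv)\,ds+O(1),
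\]
and the existence of the limit follows from Weyl's equidistribution theorem.

With $\sigma_3=\operatorname{diag}(1,-1)$, the antilinear map $u\mapsto\sigma_3\overline{u(-\bar z)}$ preserves $L^2_{0,p}$ and commutes with $T$. So the zeros of $\Theta_j(\alpha v)$, with their orders, are symmetric about the real axis. Suppose that $\alpha_0\in\RR$ is a zero of odd order. The real $s$ for which $sv$ is close to $0$ in the Jacobian have bounded gaps. For such $s$, Rouch\'e's theorem gives an odd number of zeros in a small disc centred at $\alpha_0+s$. One of them must be real.
\end{proof}

\section{Trigonometric polynomials}\label{s:trig}

Write $U_\pm(z,w)=U(\pm z,\pm w)$. If a trigonometric polynomial satisfied \eqref{eq:ratio}, then $U_+=r(z)U_-$ would hold for all $w$. Each $U_+(\cdot,w)$ would then be an entire function of exponential type vanishing on $-z_0+\Lambda$, and so would be zero. Thus Theorem \ref{t:exact} does not apply to trigonometric polynomials directly. We shall replace the real torus $w=\bar z$ by a graph $w=f(z)$, depending on $\arg\alpha$, on which it applies up to an oscillating error.

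\subsection{Deformation of the torus}

\begin{lemm}\label{l:def}
Let $U\in\mathscr V_\varrho$, and let $f\in W^{1,3}_{\rm loc}(\CC)$ have its graph in $X_\varrho$ and satisfy
\begin{equation}\label{eq:feq}
f(z+\gamma)=f(z)+\bar\gamma,\qquad f(\omega z)=\bar\omega f(z).
\end{equation}
Then $D(\alpha)$ is conjugate to $2D_{\bar z}+\alpha V(z,f(z))\,\partial_{\bar z}f$. The conjugating matrix is in $W^{1,3}_{\rm loc}$, is entire in $\alpha$, and preserves the spaces $L^2_{0,p}$.
\end{lemm}

\begin{proof}
Locally in $z$, take an invertible holomorphic solution $N$ of
\[
\partial_wN=-\tfrac{i\alpha}2V(z,w)N .
\]
The matrix $N(z,f(z))N(z,\bar z)^{-1}$ does not depend on the choice of $N$. It is therefore globally defined and commutes with the symmetries. By the chain rule, $N(z,\bar z)$ and $N(z,f(z))$ are fundamental solutions of the two operators.
\end{proof}

\subsection{A reference potential}

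Take $P,Q,\Sigma$ and $U_\star$ from \eqref{eq:star}. For small $\epsilon>0$ put
\[
\mathbf d=\frac{|\phi PQ|^2}{(1+|\phi|^2)^8},\qquad \Psi=\erf(\sqrt{\mathbf d}/\epsilon),\qquad U_0=\frac{3\Psi}{\sqrt{\mathbf d}}\,U_\star .
\]
The function $\mathbf d$ is real analytic, even and $\Lambda$-periodic, and $\erf(\sqrt x)/\sqrt x$ is entire. So $U_0$ has genus one and is holomorphic in $X_{2\varrho}$, for some $\varrho$ independent of $\epsilon$. Let $d\xi=dt/y$. The form \eqref{eq:J} of $U_0$ is
\[
\lambda_0=\Psi\,d\bar\xi .
\]
We use the same letter for its extension $(U_{0,+}U_{0,-})^{1/2}dw$.

Let $B_1\subset\CC/\Lambda$ be the set of six zeros of $PQ(t)$, and let $B=B_1\cup\{0,\pm z_0\}$. Near $b\in B$ we centre $\xi$ at a point of $\Sigma$ over $b$, and choose a coordinate $\zeta$ on the torus with $\xi=\zeta^\nu$. Here
\[
\nu=\tfrac12\ \text{ on }B_1,\qquad \nu=\tfrac32\ \text{ at }\pm z_0,\qquad \nu=3\ \text{ at }0 .
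\]
Put $\tilde\zeta=\overline{\zeta(\bar w)}$. For $b\ne0$ we have $\mathbf d=\mathsf a^2\zeta\tilde\zeta\,(1+O(|\zeta|+|\tilde\zeta|))$, with $\mathsf a>0$.

The maps $(t,y)\mapsto(t,-y)$ and $(t,y)\mapsto(1/t,y/t^2)$ generate a group of automorphisms of $\Sigma$ which multiply $d\xi$ by $\pm1$. We call a function \emph{odd} if it transforms in the same way. Each point of $\Sigma$ over $B$ is fixed by an element acting as $\xi\mapsto-\xi$, so odd functions vanish there. Let $\mathbf r$ be the distance to these points in the metric $|d\xi|$.

Let $c_0$ be the mean of $\Psi$ over $\Sigma$. Then
\[
\lambda_0=c_0\,d\bar\xi+\bar\partial s
\]
for a unique odd function $s$. As $\epsilon\to0$, we have $\Psi\to1$ boundedly almost everywhere. So $c_0\to1$, and $s\to0$ uniformly.

Let $\kappa$ be a radial cutoff function near each point of $B_1$, supported in $|\zeta|<\epsilon^2$ and equal to $1$ near $|\zeta|\le\epsilon^2/2$. Let $D'$ be the union of the discs $|\zeta|<\epsilon^2/2$. For $c\in\CC$ define
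\[
\beta[c]=\re(c\,d\bar\xi)-d\big(\kappa\re(c\bar\xi)\big),\qquad \lambda[c]=2\beta[c]^{0,1}.
\]
The form $\beta[c]$ is real and closed, and it vanishes over $D'$. The map $c\mapsto\beta[c]$ induces a real linear isomorphism $\CC\to H^1(\Sigma,\RR)$.

\begin{lemm}\label{l:inv}
There are $\eta_0,\epsilon>0$ such that, for $z\notin B$, $\theta\in\RR$ and $|\delta|\le\eta_0\mathbf r$, the equation
\begin{equation}\label{eq:F}
\int_{\bar z}^{w}\lambda_0=-s-2c_0e^{-i\theta}\kappa\re(e^{i\theta}\bar\xi)+\delta
\end{equation}
has a solution $w=F(z,\theta,\delta)$ with $|F-\bar z|<\varrho/2$. It is smooth, holomorphic in $\delta$, and equivariant under translations, rotations and $z\mapsto-z$. Moreover:
\begin{enumerate}
\item $U_{0,\pm}(z,F)\neq0$;
\item $|F|\asymp|z|$ near $0$, and $|F\mp\bar z_0|\asymp|z\mp z_0|^{1/2}$ near $\pm z_0$;
\item over $D'$, $F$ is a holomorphic function of $z$ and $\delta/\xi$, including at $B_1$, and $U_{0,+}(z,F)$ or $U_{0,-}(z,F)$ is non-zero there.
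\end{enumerate}
\end{lemm}

\begin{proof}
We first choose small discs around the points of $B$, then $\eta_0$, and then $\epsilon$.

Outside the discs of half the radius, $\Psi\to1$ in a fixed complex neighbourhood of the real torus. There the inverse function theorem gives a unique solution close to $\bar z$.

In the disc around $b$, put
\[
S(\zeta,\tilde\zeta)=\int_0^{\tilde\zeta}\Psi\,d(\tilde\zeta^\nu),\qquad A=S(\zeta,\bar\zeta)-c_0\bar\xi-s .
\]
The function $A$ is an odd holomorphic function of $\xi$, and it tends to $0$ uniformly with $\epsilon$. By the Schwarz lemma, $A=o(1)\xi$. Equation \eqref{eq:F} becomes
\begin{equation}\label{eq:S}
S(\zeta,\tilde\zeta)=c_0\bar\xi+A+\delta-2c_0e^{-i\theta}\kappa\re(e^{i\theta}\bar\xi).
\end{equation}

\underline{Where $\kappa=0$.} The right hand side is $\bar\xi\,(1+O(\eta_0)+o(1))$. Write $\tilde\zeta=\bar\zeta e^\sigma$. If $b=0$, then $S/\bar\xi=e^{3\sigma}(1+o(1))$, and there is a unique small solution $\sigma$. If $b\ne0$, we compare $S/\bar\xi$ with
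\[
\Gamma(\sigma)=\nu e^{\nu\sigma}\int_{-\infty}^0\erf\big(\mathsf a|\zeta|e^{(\sigma+u)/2}/\epsilon\big)e^{\nu u}\,du .
\]
For $x>0$ we have $0\le x\erf'(x)\le\erf(x)$. So for real $\sigma$,
\[
\nu\le(\log\Gamma)'\le\nu+\tfrac12,\qquad \Gamma(\sigma)\asymp e^{\nu\sigma}\min(1,|\zeta|e^{\sigma/2}/\epsilon).
\]
The unique real root $\sigma_0$ of $\Gamma=1$ therefore satisfies
\begin{equation}\label{eq:sigma}
e^{\sigma_0}\asymp\max(1,\epsilon/|\zeta|)^{1/(\nu+1/2)},\qquad |\zeta|e^{\sigma_0}\le C(|\zeta|+\epsilon).
\end{equation}
The function $\log\erf(e^x)$ has bounded derivatives in a strip around the real axis. Hence, on a disc of fixed radius around $\sigma_0$, the second derivative of $\log\Gamma$ is bounded and
\[
\log(S/\bar\xi)=\log\Gamma(\sigma)+O(|\zeta|+\epsilon),
\]
with constants independent of $\zeta$ and $\epsilon$. By Rouch\'e's theorem, \eqref{eq:S} has a unique solution $\sigma$ in a smaller fixed disc around $\sigma_0$, and $\partial_\sigma S\neq0$ there. For $|\zeta|$ bounded below we have $\sigma_0\to0$, so this solution agrees with the one found outside. The bound on $|F-\bar z|$ and property (2) follow from \eqref{eq:sigma}.

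\underline{Near $B_1$.} The function $S/\xi$ is holomorphic in $(\zeta,\tilde\zeta)$. For any fixed $M$,
\[
\frac S\xi=\frac{\mathsf a\,\tilde\zeta}{\sqrt\pi\,\epsilon}(1+o(1)),\qquad |\zeta|\le2\epsilon^2,\quad|\tilde\zeta|\le2M\epsilon .
\]
The right hand side of \eqref{eq:S}, divided by $\xi$, is bounded by $5$. So for large $M$ there is a unique solution with $|\tilde\zeta|\le M\epsilon$. By \eqref{eq:sigma} it agrees with the previous one where $\kappa=0$. Where $\kappa=1$, the right hand side of \eqref{eq:S} equals $A+\delta-c_0e^{-2i\theta}\xi$. Also $U_{0,+}U_{0,-}$ is a non-zero multiple of $(\partial_{\tilde\zeta}S)^2$, which is $\zeta$ times a non-vanishing function. This gives (3).

In each region $\partial_wS\ne0$ at the solution, which is (1). Equivariance follows from uniqueness.
\end{proof}

From now on $\epsilon$ is fixed, and constants may depend on it.

We record the Taylor expansions of $U\in\mathscr V_\varrho$. Near $z_0$, write $z'=z-z_0$ and $w'=w-\bar z_0$, and give these variables weights $2$ and $1$. The symmetries \eqref{eq:sym} allow only weights $\equiv1\bmod3$ in $U_+$, and only weights $\equiv0\bmod3$ in $U_-$. Near $0$ they allow, in degree at most two, only the monomials $z$ and $w^2$. So by \eqref{eq:three},
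\begin{equation}\label{eq:taylor}
\begin{gathered}
U_+=a_1w'+O(|z'|^2),\quad U_-=a_2z'w'+O(|z'|^3),\qquad |w'|\asymp|z'|^{1/2},\\
U_\pm=a_3w^2+O(|z|^3),\qquad |w|\asymp|z|.
\end{gathered}
\end{equation}
The expansions at $-z_0$ follow by symmetry. From its formula, $U_0$ satisfies \eqref{eq:three} and has $a_1a_2a_3\neq0$.

We take $\mathscr U=\{U\in\mathscr V_\varrho:\|U-U_0\|<\eta\}$, with $\eta$ small. The partial sums of the Fourier series of $U_0$ over discs are admissible, and they converge uniformly on $X_\varrho$. They satisfy \eqref{eq:three} up to errors which tend to zero. These errors lie in the finite dimensional image of the admissible trigonometric polynomials under the three functionals, so they can be removed by small corrections. Hence $\mathscr U$ contains trigonometric polynomials.

\subsection{A torus with real action}

\begin{prop}\label{p:section}
Let $U\in\mathscr U$, with $\eta$ small. For each $\theta$ there are $c=c(\theta)\ne0$ and an odd function $f=f_\theta$ as in Lemma \ref{l:def}, both continuous in $\theta$, such that $f$ is holomorphic in $D'$ and
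\begin{equation}\label{eq:real}
e^{i\theta}(U_+U_-)^{1/2}(z,f)\,\bar\partial f=\lambda[c].
\end{equation}
Moreover,
\begin{equation}\label{eq:psi}
\frac{U_+}{U_-}(z,f)=r_\theta\,e^{2\psi},\qquad r_\theta=\frac{t-t_\theta}{\phi\,(1-t_\theta t)},
\end{equation}
where $t_\theta$ is continuous and close to $2$, and $\psi\in W^{1,3}$ is invariant under translations and rotations. The function $\partial_{\bar z}\psi$ is bounded, and is $O(|z\mp z_0|^{1/2})$ near $\pm z_0$. It is continuous in $(z,\theta)$ for $z\ne0,\pm z_0$, and it vanishes wherever $\beta[c]$ does.
\end{prop}

\begin{proof}
Outside $D'$ define $E(z,\theta,\delta)$ by
\[
1+E=\Big(\frac{U_{0,+}U_{0,-}}{U_+U_-}\Big)^{1/2}\big(z,F(z,\theta,\delta)\big).
\]
By Lemma \ref{l:inv} and \eqref{eq:taylor}, $E=O(\eta)$. Near $b\in\{0,\pm z_0\}$ we have $E=E_b+O(\eta|z-b|)$, where the constant $E_b$ does not depend on $\delta$.

We look for $f=F(z,\theta,\delta(z))$, with $\delta$ an odd function on $\Sigma$, and for $c=c_0e^{i\theta}+c'$. Applying $\bar\partial$ to \eqref{eq:F} gives
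\[
(U_{0,+}U_{0,-})^{1/2}(z,f)\,\bar\partial f=e^{-i\theta}\lambda[c_0e^{i\theta}]+\bar\partial\delta .
\]
So \eqref{eq:real} follows from
\begin{equation}\label{eq:fix}
e^{i\theta}\bar\partial\delta-\lambda[c']=E(z,\theta,\delta)\,\lambda[c_0e^{i\theta}+c'],
\end{equation}
where the right hand side is taken to be zero over $D'$.

Consider first the linear equation $e^{i\theta}\bar\partial\delta-\lambda[c']=h\,d\bar\xi$, where $h$ is invariant under the group and has mean $\langle h\rangle$. Its unique odd solution is
\[
c'=-\langle h\rangle,\qquad e^{i\theta}\delta=\bar\partial^{-1}\big((h-\langle h\rangle)d\bar\xi\big)-2\kappa\re(c'\bar\xi).
\]
Suppose that $|h|\le1$, and that $|h(\xi)-h(0)|\le|\xi|^{1/3}$ near each point over $B$. Subtract $(h(0)-\langle h\rangle)\bar\xi$ near such a point, and use $\delta(0)=0$ together with
\[
\int_{|\xi'|<1}\Big|\frac1{\xi-\xi'}+\frac1{\xi'}\Big|\,|\xi'|^{1/3}\,dm(\xi')\le C|\xi| .
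\]
This gives $\sup|\delta|/\mathbf r+|c'|\le C$.

Since $|z-b|\le C|\xi|^{1/3}$, the right hand side of \eqref{eq:fix} has size $O(\eta)$ in this sense. By Cauchy estimates in $\delta$, it has Lipschitz constant $O(\eta)$ on the ball $\sup|\delta|/\mathbf r+|c'|\le\eta_0/2$. For small $\eta$ the contraction principle gives a solution, continuous in $\theta$, with $c'=O(\eta)$.

Over $D'$ the function $\delta$ is holomorphic and odd. So $f$ is holomorphic in $D'$, by Lemma \ref{l:inv}(3). By Lemma \ref{l:inv}(2), $f$ is continuous at $0$ and $\pm z_0$. From \eqref{eq:real} and \eqref{eq:taylor},
\[
\partial_{\bar z}f=O(1)\ \text{ near }0,\qquad \partial_{\bar z}f=O(|z\mp z_0|^{-1/2})\ \text{ near }\pm z_0 .
\]
Thus $\partial_{\bar z}f\in L^3_{\rm loc}$, and so $f\in W^{1,3}_{\rm loc}$. The identities \eqref{eq:feq} and $f(-z)=-f(z)$ follow from the equivariance of $F$.

Outside $D'$ the quotient in \eqref{eq:psi} equals $r\,(1+O(\eta))$. In each disc of $D'$ it is meromorphic and, by Rouch\'e's theorem, has one simple zero or pole. By symmetry the zeros lie over a single point $t_\theta=2+O(\eta)$, and the poles lie over $1/t_\theta$. Dividing by $r_\theta$ leaves a function equal to $1+O(\eta)$ everywhere, and this defines $\psi$. Finally,
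\[
2\partial_{\bar z}\psi=\partial_w\log(U_+/U_-)(z,f)\;\partial_{\bar z}f .
\]
By \eqref{eq:taylor} and Cauchy estimates in $w$, the first factor is $O(1)$ near $0$ and $O(|z\mp z_0|)$ near $\pm z_0$. Together with \eqref{eq:real}, this gives the remaining claims.
\end{proof}

\subsection{Proof of Theorem \ref{t:trig}}

Let $\Sigma_\theta$ and $J_\theta$ be the curve and the matrix \eqref{eq:J} defined by $r_\theta$. Away from $D'$ we identify $\Sigma_\theta$ with $\Sigma$. Since the forms $\beta[\cdot]$ vanish over $D'$, they are closed forms on $\Sigma_\theta$ with the same periods.

By Lemma \ref{l:def}, followed by conjugation with $e^{\psi\sigma_3/2}$, the operator $\frac i2D(\alpha)\,d\bar z$ is equivalent to
\begin{equation}\label{eq:red}
\bar\partial+\tfrac{i\alpha}2e^{-i\theta}\lambda[c]J_\theta+\tfrac12(\bar\partial\psi)\sigma_3 .
\end{equation}
For every $c''\in\CC$, the matrix $\lambda[c'']J_\theta$ is $d\bar z$ times a matrix subordinate to $r_\theta$. Let $v_\theta$ be the number attached in \S\ref{s:curve} to $e^{-i\theta}\lambda[c]J_\theta$. It is non-zero, because $\beta[c]$ has non-zero class and $H^1(\Sigma_\theta,\RR)\to H^1(\Sigma_\theta,\mathcal O)$ is injective. By Proposition \ref{p:abel}, if the last term of \eqref{eq:red} is omitted, the characteristic values are the zeros of $\Theta_j^\theta(\alpha v_\theta)$. It remains to show that this term has a vanishing effect.

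Write $\alpha=Re^{i\theta}+\mu$, with $\mu$ bounded. Choose $\ell\in\CC$, with $|Rc-\ell|\le C$, such that $\beta[\ell]$ has periods in $2\pi\ZZ$. Let
\[
\Phi:\Sigma_\theta\to\RR/2\pi\ZZ
\]
be the primitive of $\beta[\ell]$ which vanishes at $[0]$. It changes sign with $y$. So it lies in $\pi\ZZ$ at the branch points, and it is locally constant over $D'$. It follows that
\[
G=e^{-i\Phi J_\theta}=\cos\Phi-i(\sin\Phi)J_\theta
\]
is a single valued function of $z$, has determinant one, and commutes with the symmetries. It is Lipschitz: near $\pm z_0$, $\sin\Phi$ vanishes like $|z\mp z_0|^{3/2}$, while $J_\theta=O(|z\mp z_0|^{-1/2})$.

Since $\sigma_3J_\theta=-J_\theta\sigma_3$, conjugation by $G$ turns \eqref{eq:red} into
\begin{equation}\label{eq:osc}
\begin{gathered}
\bar\partial+\tfrac i2\big(\lambda[Rc-\ell]+\mu e^{-i\theta}\lambda[c]\big)J_\theta+W\,d\bar z,\\
W=\tfrac12(\partial_{\bar z}\psi)\,\sigma_3\big(\cos2\Phi-i(\sin2\Phi)J_\theta\big).
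\end{gathered}
\end{equation}
By Proposition \ref{p:section}, $W$ is bounded uniformly in $R$ and $\theta$.

Take any sequence with $R_n\to\infty$. After passing to a subsequence, $\theta_n\to\theta$ and $R_nc(\theta_n)-\ell_n$ converges. The middle term of \eqref{eq:osc} then converges in $L^\infty$, locally uniformly in $\mu$.

Away from $B$ we have $d\Phi_n/R_n\to\beta[c(\theta)]$ smoothly. Integration by parts shows that $e^{\pm2i\Phi_n}\to0$ weakly on the set where $\beta[c(\theta)]\neq0$. The coefficients of these exponentials in $W_n$ converge boundedly almost everywhere, and their limits vanish outside that set. Hence $W_n\to0$ weak-$*$ in $L^\infty$.

The inclusion $H^{1/2}\to L^2$ and the operator $\partial_{\bar z}^{-1}:L^2_0\to H^{1/2}$ are both compact. Therefore
\[
\|\partial_{\bar z}^{-1}W_n\|_{H^{1/2}\to H^{1/2}}\longrightarrow0 .
\]
So after composition with $\partial_{\bar z}^{-1}$, the families \eqref{eq:osc} with and without $W_n$ converge in norm to the same holomorphic Fredholm family in $\mu$.

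By Proposition \ref{p:abel}, the characteristic values of the limit are the zeros of $\Theta^\theta_j(x+\mu v_\theta)$, for some $x$. In genus one these zeros are simple, and the sets for $j=1$ and $j=2$ are disjoint translates of a lattice. By the operator form of Rouch\'e's theorem \cite[Appendix C]{DZ}, on each $L^2_{0,p}$ the characteristic values of both sequences converge to these zeros, with multiplicities.

Consequently, every sufficiently large magic angle is an algebraically simple characteristic value on each space where it occurs. It cannot occur both on $L^2_{0,2}$ and on one of the other two spaces. The spectra of $T$ on $L^2_{0,0}$ and $L^2_{0,1}$ coincide \cite[Proposition 2.2]{BHZ}. So the points approximated by zeros of $\Theta_j^\theta$ have $m(\alpha)=j$. The sequence was arbitrary, so \eqref{eq:BS} holds uniformly.

The zeros of $\Theta_j^\theta(\alpha v_\theta)$ form a shifted lattice of density $|v_\theta|^2/\im\tau_\theta$. Take $\varphi=L^{-2}\varphi_0(\cdot/L)$, where $\varphi_0\ge0$ has integral one. The second sum in \eqref{eq:BS} then tends to this density as $L\to\infty$, uniformly in $R$ and $\theta$. Integrate \eqref{eq:BS} with respect to $Re^{i\theta}$ over the truncated sector. By \eqref{eq:BS}, only $O_L(R)$ magic angles lie within distance $O(L)$ of its boundary. Letting $R\to\infty$ and then $L\to\infty$ gives \eqref{eq:sector}. \qed

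\section{Flat bands of higher multiplicity}

\begin{proof}[Proof of Theorem \ref{t:mult}]
Put $x=\phi^n$ and $\rho=(1+|x|^2)^{-1}$, so that $\rho(-z)=1-\rho(z)$. Let $\beta$ be either $\rho$ or $\rho(1-\rho)(1-2\rho)$. In both cases $x\beta$ is real analytic and $\partial_{\bar z}\beta$ is even. By \eqref{eq:phi}, the potential $U=2\pi\partial_{\bar z}(x\beta)$ is admissible, and
\[
U(z)=2\pi x\,\partial_{\bar z}\beta,\qquad U(-z)=2\pi x^{-1}\partial_{\bar z}\beta .
\]
Direct differentiation shows that the real analytic function
\[
u=\begin{pmatrix}-ix\sin\pi\alpha\beta\\ \cos\pi\alpha\beta\end{pmatrix}
\]
satisfies $D(\alpha)u=0$. Also $e^{iK\re z}u\in L^2_0$, so $u$ is a protected state. By \cite[Theorem 1]{BHZ}, the number of its zeros on $\CC/\Lambda$, counted with multiplicity, equals $m(\alpha)$.

Where $x$ is finite and non-zero, the two components of $u$ cannot both vanish. Where $x=\infty$ we have $u=(0,1)$. It remains to consider the single point where $x=0$, at which $\rho=1$.

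If $\beta=\rho$, then $u=(0,\cos\pi\alpha)$ at that point, so $u$ vanishes exactly when $\alpha\in\ZZ+\frac12$. In that case $u/x$ is smooth and non-zero there, and the zero has order $|n|$. If $\beta=\rho(1-\rho)(1-2\rho)$, then $u=(0,1)$ at that point for every $\alpha$, and $\mathcal A=\emptyset$.
\end{proof}

\end{document}
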